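# Stein fillings of subcritically fillable contact manifolds are unique up to diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,\xi)$ be a contact manifold of dimension at least five with a subcritical Stein filling. We prove that every Stein filling of $(M,\xi)$ is diffeomorphic to the subcritical one, with no hypothesis on the fundamental group or the first Chern class. This gives a classification of subcritically fillable contact manifolds up to contactomorphism in terms of simple homotopy theory. It also gives, in every odd dimension at least five, infinitely many non-contactomorphic Stein fillable contact structures on one manifold that are homotopic as almost contact structures and have exact symplectomorphic symplectizations.

## 1. Introduction

Throughout, $n\ge3$. Contact manifolds are closed, connected and cooriented. We use Weinstein domains, which are equivalent to Stein domains up to deformation [CE].

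Let $W_0$ be a subcritical Weinstein domain of dimension $2n$ with contact boundary $(M,\xi)$. By Cieliebak's theorem ([Ci], [CE, §14.4]), $W_0$ is deformation equivalent to $V\times D^2$ for a Weinstein domain $V$. We call $P=V\times\{\mathrm{pt}\}\subset M$ a *page*.

### Previous results

- Eliashberg, Floer and McDuff [Mc] proved that symplectically aspherical fillings of the standard sphere are diffeomorphic to the ball.
- Extending homological results of Oancea and Viterbo [OV], Barth, Geiges and Zehmisch [BGZ] proved that such fillings of $M$ are diffeomorphic to $W_0$ if $M$ is simply connected. They also treated certain cases where the Whitehead group $\mathrm{Wh}(\pi_1M)$ vanishes. For arbitrary $\pi_1M$ they proved that all subcritical Stein fillings are *homotopy equivalent*.
- Zhou [Zh] proved that the *interior* of a symplectically aspherical filling is unique up to diffeomorphism if $\pi_1M$ is abelian. The filling itself is unique if in addition $\mathrm{Wh}(\pi_1M)=0$.
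- In dimension five, Ding, Geiges and Zhang [DGZ] classified the subcritically fillable contact manifolds with trivial or finite cyclic fundamental group.

What these results leave undetermined for Stein fillings is Whitehead torsion. The difficulty is that the symplectization does not see it. Courte [Co1] showed that the two ends of a flexible Weinstein h-cobordism, of any torsion, have exact symplectomorphic symplectizations. In his examples the ends are distinguished by their diffeomorphism types [Co1] or their almost contact structures [Co2].

### New results

**Theorem A.** *Let $W$ be any Weinstein filling of $(M,\xi)=\partial W_0$. Then the inclusion $P\to W$ is a simple homotopy equivalence. There is a diffeomorphism $W_0\to W$ preserving the homotopy class of the almost complex structure. If $W$ is flexible, for example subcritical, it is deformation equivalent to $W_0$.*

Consider pairs $(Q,E)$, where $Q$ is a finite connected CW complex of dimension at most $n-1$ and $E\to Q$ is a complex vector bundle of rank $n$. Call two pairs *equivalent* if there is a simple homotopy equivalence $e\colon Q\to Q'$ with $e^*E'\cong E$.

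**Theorem B.** *Taking the spine and the tangent bundle of a subcritical filling gives a bijection from contactomorphism classes of subcritically fillable contact $(2n-1)$-manifolds to equivalence classes of pairs $(Q,E)$.*

*In particular, subcritically fillable contact 5-manifolds are classified by finite 2-complexes $Q$ with a class $c_1\in H^2(Q;\mathbb Z)$, up to simple homotopy equivalence.*

**Theorem C.** *For every $n\ge3$ there is a closed $(2n-1)$-manifold with infinitely many pairwise non-contactomorphic Stein fillable contact structures that are all homotopic as almost contact structures and all have exact symplectomorphic symplectizations.*

The proof uses that the core of $W$ is at most half-dimensional. It does not treat exact fillings that are not Weinstein, and it does not determine the symplectic structure of a non-flexible filling.

### Idea of the proof

Insert $k$ copies of $W$ into $\widehat V\times T^*S^1$, evenly spaced around the circle, to obtain a Liouville manifold $X$. A compactly supported symplectomorphism of $X$ permutes the copies cyclically. We show that its graph $\Gamma$ is Floer-theoretically isomorphic to the diagonal $\Delta$.

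We then find a Lagrangian $K$ disjoint from $\Gamma$ whose Floer complex with $\Delta$ has torsion $\pm k\,\tau(W,P)$. Because the core is half-dimensional, isomorphisms preserve torsion. Hence $k\,\tau(W,P)=0$ for all large $k$, and so $\tau(W,P)=0$.

The principle that Floer-theoretic isomorphisms are simple is due to Abouzaid and Kragh [AK] for cotangent bundles. Kim [Ki] proved it for closed Maslov zero Lagrangians in Weinstein manifolds with $c_1=0$. We need a non-compact, ungraded version, which we prove directly by an action filtration argument in the spirit of [AK]. Isotopy invariance of Floer torsion goes back to Sullivan [Su].

## 2. Torsion of $\mathbb Z/2$-graded complexes

Let $\pi$ be a group and $R=\mathbb Z\pi$. A *based complex* is a finitely generated free $\mathbb Z/2$-graded complex $(C,d)$ over $R$, with a homogeneous basis defined up to order and multiplication by elements of $\pm\pi$.

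Suppose $C$ is contractible. Choose an odd map $h$ with $dh+hd=1$. Replacing $h$ by $hdh$, we may assume $h^2=0$. Put
$$\tau(C)=[\,d+h\colon C_{\rm odd}\to C_{\rm even}\,]\in\mathrm{Wh}(\pi).$$
If $h'$ is another choice, then $dh+h'd$ conjugates $d+h$ to $d+h'$. This automorphism is the identity on the direct summand $\operatorname{im}d$ and on the quotient by it, so it is trivial in $K_1(R)$ in each degree. Thus $\tau(C)$ is well defined. For $\mathbb Z$-graded complexes it is the usual torsion [Mi].

Call $C$ *simply acyclic* if it is contractible and $\tau(C)=0$. Call a chain map *simple* if its cone is simply acyclic.

**Lemma 1.**

(a) *In a short exact sequence of based complexes with compatible bases, if two terms are simply acyclic, so is the third. In particular, the source of a simple map is simply acyclic if and only if its target is.*

(b) *Suppose $C$ has a finite filtration by based subcomplexes with quotients $C_j\otimes_{\mathbb Z}R$, where each $C_j$ is an acyclic based complex over $\mathbb Z$. Then $C$ is simply acyclic.*

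*Proof.* (a) The sequence splits as modules, so if two terms are contractible then all three are. The sequence then splits as complexes, by a block unitriangular change of basis. Hence torsion is additive.

(b) Each $C_j$ is contractible, because subgroups of free abelian groups are free. Since $K_1(\mathbb Z)=\{\pm1\}$, each quotient is simply acyclic. Apply (a). ∎

## 3. Floer complexes and their torsion

### 3.1. Standard input

Let $(Y,\lambda)$ be a Liouville manifold of finite type, with Liouville field $Z$. Its *core* is the compact set of points with bounded forward $Z$-orbit. A function $H$ is *homogeneous* where $Z\cdot H=H$. We use the convention $\iota_{X_H}d\lambda=-dH$.

A *brane* is a connected, properly embedded exact Lagrangian $L$ with one end, which is $Z$-invariant outside a compact set. It comes with a primitive $f_L$ of $\lambda|_L$, an orientation, and a relative spin structure for a fixed background bundle on $Y$.

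A tuple of branes is *admissible* if its members are pairwise disjoint outside a compact set. An *admissible isotopy* is an exact isotopy through admissible tuples. The action of $x\in L\cap L'$ is
$$\mathcal A(x)=f_L(x)-f_{L'}(x).$$
Almost complex structures are compatible, possibly domain-dependent, and $Z$-invariant outside a compact set.

We use the following standard facts of exact Floer theory over $\mathbb Z$. See [Se] and [GPS, §§3.2–3.3], and see [Fl], [FO] for the comparison with Morse theory. We order the arguments of $CF$ so that the differential increases $\mathcal A$.

**(F1)** Transverse admissible tuples have finitely generated $\mathbb Z/2$-graded Floer complexes, with operations $\mu^1,\mu^2,\mu^3$ satisfying the $A_\infty$ relations. The area of a holomorphic polygon is the action of its output minus the sum of the actions of its inputs. A change of almost complex structure induces a chain map that is the identity plus terms that strictly increase action. These maps respect products up to filtered homotopy.

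**(F2)** Admissible isotopies induce isomorphisms of Floer cohomology that respect products. An admissible isotopy of a pair factors into an ambient Hamiltonian isotopy and a compactly supported isotopy of the second brane [GPS, Lemma 3.21].

For the latter, the continuation map counts strips with a moving boundary condition on the second brane. The area formula holds up to an error that tends to zero with the length of the isotopy. The same is true of the homotopies which show that the reversed isotopy gives a homotopy inverse.

**(F3)** A *push-off* $L^+$ is the image of $L$ under the short-time flow of a Hamiltonian that is positive and homogeneous at infinity, up to a constant. Branes with a common end form a unital category with
$$\mathrm{Hom}(L,L')=HF(L,L'^+).$$
There is a ring isomorphism $\mathrm{End}(L)\cong H^*(L;\mathbb Z)$. If the Hamiltonian is Morse on $L$, this comes from identifying $CF(L,L^+)$ with its Morse cochain complex.

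Multiplication by the unit is the continuation map of the push-off, up to a homotopy whose loss of action tends to zero with the size of the push-off. In particular, let $K$ be transverse to $L$, with $(K,L)$ admissible, and fix an action window whose endpoints are not actions of $K\cap L$. For sufficiently small successive push-offs $L',L''$ of $L$, multiplication by the unit $CF(K,L')\to CF(K,L'')$ is a quasi-isomorphism on that window.

Now suppose $K$ carries a principal $\pi$-covering $\widetilde K\to K$. Let $CF(K,L;R)$ be generated over $\mathbb Z$ by the lifts to $\widetilde K$ of the points of $K\cap L$. Each strip or polygon acts by lifting its side on $K$. This is a based complex over $R$, and the operations above lift to it.

### 3.2. Small curves

Fix a domain-independent almost complex structure $J_0$.

**Lemma 2.** *Let $S\subset Y$ be closed, with $K\cap S$ compact and countable. There are an open neighbourhood $O$ of $K\cap S$ in $K$ over which $\widetilde K$ is trivial, a compact set $N\subset Y\setminus S$, and $\delta>0$ with the following property.*

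*Let $u$ be a holomorphic polygon for an almost complex structure equal to $J_0$ on $N$. Suppose one side of $u$ lies on $K$ with endpoints in $O$, and the other sides miss $N$. If $u$ has area less than $\delta$, then its side on $K$ lies in $O$.*

*Proof.* The set $K\cap S$ is compact and totally disconnected. So it is a finite disjoint union of compact sets, each contained in an evenly covered open set. Thicken these disjointly to obtain a relatively compact $O$.

The frontier $\partial O$ is compact and misses $S$. Let $N$ be a compact neighbourhood of $\partial O$ in $Y\setminus S$. If the side on $K$ leaves $O$, it passes through a point of $\partial O$. In a ball of fixed radius about that point, $u$ is a proper $J_0$-holomorphic curve with boundary on $K$. The monotonicity inequality bounds its area below by a constant $\delta>0$. ∎

Requiring $J=J_0$ on $N$ does not obstruct transversality, since $J$ can be perturbed near the corners of the polygons.

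We use Lemma 2 through the following criterion. Given levels $c_0<\dots<c_l$, filter the Floer complexes by the subcomplexes $\{\mathcal A>c_j\}$.

**Criterion.** *Let $\Phi\colon CF(K,L;R)\to CF(K,L';R)$ be a filtered chain map defined by counting polygons. Suppose that every curve contributing to the associated graded complexes or to $\operatorname{gr}\Phi$ satisfies the hypotheses of Lemma 2 and has area less than $\delta$. If $\operatorname{gr}\Phi$ is a quasi-isomorphism with $\mathbb Z$ coefficients, then $\Phi$ is simple.*

Indeed, use the basis given by a section of $\widetilde K$ over $O$. In this basis each graded piece of the cone of $\Phi$ is induced from an acyclic complex over $\mathbb Z$, so Lemma 1(b) applies.

### 3.3. Isotopy invariance

A *bottom* of an admissible pair $(L,L')$ is a transverse intersection point whose action is strictly smaller than that of every other intersection point. After a small perturbation making the pair transverse, the coefficient of the bottom in a cocycle defines a homomorphism
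$$\beta\colon HF(L,L')\to\mathbb Z,$$
up to sign.

**Lemma 3.**

(a) *Whether $CF(K,L;R)$ is simply acyclic depends only on the admissible isotopy class of $(K,L)$.*

(b) *Along an admissible isotopy with a continuously varying bottom, $\beta$ is preserved up to sign.*

*Proof.* By (F1), a change of almost complex structure induces a unitriangular isomorphism. This is simple and preserves $\beta$. By (F2), it therefore suffices to treat a compactly supported isotopy $L_t$ of the second brane.

(a) After a generic perturbation, $K\cap L_t$ is finite for all $t$ and transverse for all but finitely many $t$. Fix $t_0$ and apply Lemma 2 with $S=L_{t_0}$. Choose levels $c_j$, spaced less than $\delta/2$ apart, that enclose and avoid the actions of $K\cap L_{t_0}$.

Let $t,t'$ be transverse parameters close enough to $t_0$. The continuation maps between them, and the homotopies in (F2), preserve the filtration. So the continuation map is a quasi-isomorphism on each graded piece. The curves contributing to the graded pieces have area less than $\delta$. By the criterion, the continuation map is simple. Compactness of the parameter interval proves (a).

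(b) Near each $t_0$, use a single level slightly above the action of the bottom. The continuation maps and homotopies preserve this filtration, so they induce isomorphisms of the rank one quotients. The same argument shows that $\beta$ does not depend on the small perturbation. ∎

### 3.4. Isomorphic branes

**Proposition 4.** *Suppose the core of $Y$ is contained in a countable union of submanifolds of dimension at most $\frac12\dim Y$. Let $\Delta$ be a $Z$-invariant brane. Let $\Gamma$ be a brane that agrees with $\Delta$ outside a compact set and is isomorphic to $\Delta$, by an even isomorphism, in the category of (F3). Let $(K,\Delta)$ be admissible.*

*Then $CF(K,\Delta;R)$ is simply acyclic if and only if $CF(K,\Gamma;R)$ is.*

*Proof.* Normalize the primitives so that $f_\Delta=0$ and $f_\Gamma$ has compact support. By Lemma 3 we may perturb $K$ so that, near the core, it is transverse to the given submanifolds, and so that it is transverse to $\Delta$.

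Put $S=\Delta\cup\mathrm{Core}(Y)$. Then $K\cap S$ is compact and countable. Let $O,N,\delta$ be given by Lemma 2.

*Choice of levels.* The set $\Sigma=f_K(K\cap S)\subset\mathbb R$ is compact and countable. Choose $c_0<\dots<c_l$ outside $\Sigma$, with $\Sigma\subset(c_0,c_l)$ and $c_{j+1}-c_j<\delta/2$. Choose $\eta>0$ with $20\eta<\delta$ and $\operatorname{dist}(c_j,\Sigma)>20\eta$ for all $j$.

*Shrinking $\Gamma$.* Let $\Gamma_s$ be the image of $\Gamma$ under the Liouville flow for time $-s$. This is a compactly supported exact isotopy, and it multiplies the primitive by $e^{-s}$. For large $s$, the set $\Gamma_s\setminus\Delta$ lies in any prescribed neighbourhood of the core. So for large $s$ the brane $L=\Gamma_s$ satisfies
$$L\cap N=\emptyset,\qquad K\cap L\subset O\cap\{\operatorname{dist}(f_K,\Sigma)<\eta\},\qquad \sup|f_L|<\eta. \tag{1}$$
The brane $\Delta$ satisfies (1) as well. Perturb $\Gamma_s$ slightly to make it transverse to $K$.

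Let $L_0,L_1,L_2,L_3$ be successively larger push-offs of $\Delta,\Gamma_s,\Delta,\Gamma_s$, in general position. Take them so small that they satisfy (1) and that the last assertion of (F3) applies to all the windows $(c_j,c_{j+1})$.

Let $a\colon\Delta\to\Gamma_s$ be an even isomorphism. Choose cocycles $a_i\in CF(L_{i-1},L_i)$, for $i=1,2,3$, representing $a,a^{-1},a$. They define chain maps
$$\Phi_i=\pm\mu^2(a_i,\cdot)\colon CF(K,L_{i-1};R)\to CF(K,L_i;R).$$

*Action estimates.* By (1), the generators of $CF(K,L_i)$ have action within $2\eta$ of $\Sigma$. The generators of $CF(L_i,L_j)$ have action in $(-2\eta,2\eta)$.

Hence every operation $\mu^2(b,\cdot)$ or $\mu^3(b',b,\cdot)$ on the complexes $CF(K,L_i)$ lowers action by less than $4\eta$. It therefore preserves the filtration. A strip or triangle contributing to a graded piece has area less than $\delta/2+2\eta<\delta$.

*Conclusion.* By the $A_\infty$ relations, $\Phi_2\Phi_1$ and $\Phi_3\Phi_2$ are filtered homotopic to multiplication by the unit. By (F3), they are quasi-isomorphisms on every graded piece with $\mathbb Z$ coefficients. Thus $\operatorname{gr}\Phi_2$ is both surjective and injective on cohomology.

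By the criterion, $\Phi_2$ is simple. Lemmas 1(a) and 3(a) complete the proof. ∎

## 4. Inserting $k$ copies of a filling

Let $W$ be a Weinstein filling of $M=\partial(V\times D^2)$, and put $\pi=\pi_1V$. Both $W$ and $W_0$ are obtained from $M$ by attaching handles of index at least $n\ge3$. So the inclusions identify
$$\pi=\pi_1P=\pi_1M=\pi_1W.$$

### 4.1. Two functions on a half-plane

Use coordinates $(r,p)$ on $[0,\infty)\times\mathbb R$. Make the following choices.

- Let $\rho(r,p)$ be obtained by slightly rounding the corners of $\max(r/5,|p|)$. It is homogeneous of degree one, even in $p$, and smooth and positive away from the origin. It equals $|p|$ where $r\le|p|$, and $\rho(4,0)<1$.
- Let $\gamma\colon[0,\infty)\to[0,\infty)$ be smooth, with $\gamma=0$ on $[0,1]$, $\gamma'>0$ on $(1,\infty)$, and $\gamma'=1$ on $[2,\infty)$.
- Let $(r,p)\mapsto(r,\theta_r(p))$ be a compactly supported diffeomorphism of the half-plane. Require that $\theta_r$ is independent of $r$ for $r\le2$, that $\theta_r=\mathrm{id}$ for $r\ge3$, and that $\theta_r(p)=p+5$ for $r\le2$, $|p|\le2$.

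Define
$$d_\pm(r,p)=\gamma\big(\rho(r,\theta_r(\pm p))\big).$$
These functions are smooth and non-negative, and independent of $r$ for small $r$. They have the following properties.

- **(D1)** $d_\pm=\pm p+\mathrm{const}>0$ on $\{r\le2,\ |p|\le2\}$.
- **(D2)** $d_\pm=\rho+\mathrm{const}$ outside a compact set.
- **(D3)** The critical set of $d_\pm$ is its zero set, which is compact.
- **(D4)** Both functions vanish near $(4,0)$.

Let $C\ge1$ bound the first derivatives of $d_+$, $d_-$ and $d_++d_-$.

### 4.2. The manifold $X$

Let $r\colon\widehat V\to[0,\infty)$ be the homogeneous function on the completion of $V$ with $V=\{r\le1\}$. It vanishes on the core and is smooth elsewhere. Enlarging $V$ by the Liouville flow, we may assume that every closed Reeb orbit on $\partial V$ has period greater than $C$.

Fix any integer $k>C$. Put
$$X_0=\widehat V\times(\mathbb R/k\mathbb Z)_q\times\mathbb R_p,\qquad B=\{r\le2,\ |p|\le2\}.$$
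Choose a compactly supported function $\chi_0=\psi(r)b_0(p)$ with $\chi_0=p$ on $B$ and $|\chi_0|\le|p|$. Here $0\le\psi\le1$ and $\psi=1$ on $[0,2]$. With $\epsilon=1/20$, give $X_0$ the Liouville form
$$\lambda_0=\lambda_V+p\,dq-\epsilon\,d\big(\chi_0\sin2\pi q\big).$$

The $p$-component of the Liouville field is $p-2\pi\epsilon\chi_0\cos2\pi q$. So $|p|$ grows exponentially wherever $p\neq0$. On $\{p=0\}$ the $\widehat V$-component is $Z_V$. Therefore
$$\mathrm{Core}(X_0)=\mathrm{Core}(V)\times(\mathbb R/k\mathbb Z)\times\{0\}.$$
On $B$ the Liouville field is
$$Z_V+p(1-2\pi\epsilon\cos2\pi q)\,\partial_p+\epsilon\sin(2\pi q)\,\partial_q.$$
Let $D_i$, for $i\in\mathbb Z/k$, be small congruent discs about the points $(q,p)=(i,0)$. After rounding corners, the sets $V\times D_i$ are Liouville subdomains in the interior of $B$, with boundaries contactomorphic to $M$.

Replace each of them by a copy $W_i$ of $W$, using the same gluing for all $i$. To match the contact forms, first replace $\partial W$ by a suitable graphical hypersurface in the completion of $W$. Call the resulting Liouville manifold $(X,\lambda)$. We also write $B$ for the modified region in $X$.

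The manifold $X$ has three properties that we need.

1. Translation by $1$ in $q$ extends to a diffeomorphism $\sigma$ of $X$ that preserves $\lambda$ and sends $W_i$ to $W_{i+1}$.
2. The core of $X$ lies in a countable union of submanifolds of dimension at most $n$. Indeed, $\mathrm{Core}(W_i)$ is a finite union of isotropic stable manifolds. The Liouville flow identifies the rest of $\mathrm{Core}(X)$ with a subset of $\mathrm{Core}(X_0)$.
3. $X$ carries a principal $\pi$-covering that restricts to the universal covering of each $W_i$. To obtain it, pull back the universal covering of $\widehat V$ to the complement of the $W_i$, and extend using $\pi_1M=\pi_1W$.

### 4.3. Graphs

Let $Y=X^-\times X$, with Liouville form $-\lambda\oplus\lambda$. Its core is $\mathrm{Core}(X)\times\mathrm{Core}(X)$, so it satisfies the dimension hypothesis of Proposition 4. The diagonal $\Delta$ is invariant under the Liouville flow. Define $Y_0$ from $X_0$ in the same way.

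We use $\mathrm{pr}_1^*TX$ as the background bundle. Every graph is identified with $X$ by $\mathrm{pr}_1$. This gives it an orientation, a canonical relative spin structure, and a $\pi$-covering.

Say that a smooth function $h$ on $X_0$ has *type* $j\in\mathbb Z$ if $h-jp$ is constant on $B$ and $h$ is homogeneous at infinity, up to a constant. Its time-one map is translation by $j$ on $B$. So it induces a symplectomorphism $\varphi_h$ of $X$, equal to $\sigma^j$ on $B$ and to the time-one map of $h$ elsewhere.

Let $\Gamma_h\subset Y$ be the graph of $\varphi_h$, and let $\Gamma^0_h\subset Y_0$ be the graph of the time-one map on $X_0$. The usual primitive
$$\int_0^1\big(\lambda_0(X_h)-h\big)\,dt$$
for $\Gamma_h^0$ is constant over $B$. Extending it by that constant gives a primitive for $\Gamma_h$. So both are branes.

Linear interpolation between functions of the same type gives an exact isotopy. A function of type $0$ is an ordinary Hamiltonian on $X$.

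Suppose $h$ and $f$ Poisson commute and $f$ has no non-constant closed orbit of period at most $1$ in $X_0$. Then
$$\Gamma^0_h\cap\Gamma^0_{h+f}=\{(x,\varphi_h(x)):df(x)=0\},\qquad \mathcal A=f(x). \tag{2}$$
The same description holds in $Y$ if $f$ has type $0$ or $\pm1$. For type $\pm1$ there are no intersection points over $B$. For type $0$ there is one over every point of $B$, with action the constant $f|_B$.

Finally, let $\chi$ be any compactly supported function of type $1$, and put $\Gamma=\Gamma_\chi$. This brane agrees with $\Delta$ outside a compact set.

## 5. The graph $\Gamma$ is isomorphic to the diagonal

**Proposition 5.** *There is an even isomorphism $\Delta\cong\Gamma$ in the category of (F3).*

*Proof.* Regard $d_\pm$ as functions on $X_0$. By (D4), both vanish on a small ball disjoint from $B$. Choose a function $m\le0$ supported in this ball, with a unique global minimum $x_0$ that is non-degenerate and has $m(x_0)=-1$. For small $\eta>0$, put
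$$f_\pm=d_\pm+\eta m,\qquad h_0=0,\qquad h_1=f_+,\qquad h_2=f_++f_-.$$
These functions Poisson commute, and $h_0,h_1,h_2$ have types $0,1,0$.

The flow of a function of $(r,p)$ preserves $r$ and $p$. It moves along the Reeb direction and along $q$ with speeds given by the two partial derivatives. By the choice of $V$ and $k$, and since $\eta$ is small, none of $f_+$, $f_-$, $f_++f_-$ has a non-constant closed orbit of period at most $1$.

Set $L_i=\Gamma_{h_i}$ and $L_i^0=\Gamma^0_{h_i}$. By (2), both triples are admissible, and $(x_0,x_0)$ is the bottom of every pair with $i<j$.

The triples
$$\big(\Delta,\ \Gamma_{(1-t)\chi+th_1},\ \Gamma_{th_2}\big),\qquad 0<t\le1,$$
are admissible. They identify the product on $(L_0,L_1,L_2)$ with the composition
$$\mathrm{Hom}(\Gamma,\Delta)\otimes\mathrm{Hom}(\Delta,\Gamma)\to\mathrm{End}(\Delta)=H^*(X).$$

*Step 1: the bottom coefficient for an ordinary Hamiltonian.* The function $h_2$ is an ordinary Hamiltonian on $X$. The pairs $(\Delta,\Gamma_{th_2})$ have bottom $(x_0,x_0)$ for all $0<t\le1$. For small $t$, perturb $h_2$ to a Morse function with the same global minimum.

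The coefficient of a minimum in a Morse cocycle is the $H^0$-component of its class. So Lemma 3(b) and (F3) show that
$$\beta\colon HF(L_0,L_2)=H^*(X)\to\mathbb Z\quad\text{is, up to sign, the projection to }H^0. \tag{3}$$

*Step 2: the model $Y_0$.* On $X_0$, all the $h_i$ are ordinary Hamiltonians. Scaling them identifies each of the three groups $HF(L^0_i,L^0_j)$ with $H^*(X_0)$, and identifies the product with the cup product. As in Step 1, each $\beta$ is the projection to $H^0$, up to sign. For the pair $(1,2)$, use the family $(\Gamma^0_{sh_1},\Gamma^0_{sh_1+tf_-})$.

Taking the classes corresponding to $1$, we obtain even classes $a^0\in HF(L^0_0,L^0_1)$ and $b^0\in HF(L^0_1,L^0_2)$ with
$$\beta(b^0a^0)=\pm1.$$

*Step 3: transferring the classes to $Y$.* For $\eta=0$, properties (D1) and (D3) show that $L_0\cap L_1$ is a compact subset of $(X\setminus B)^2$ on which the action is zero. The region $(X\setminus B)^2$ is common to $Y$ and $Y_0$.

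Choose a compact neighbourhood $U$ of this intersection set within the common region. Near $\partial U$, the two Lagrangians are disjoint and independent of the small parameter $\eta$. Use almost complex structures on $Y$ and $Y_0$ that agree on $U$, and that are fixed and domain-independent near $\partial U$. By monotonicity, a strip that leaves $U$ has area bounded below independently of $\eta$.

For $\eta>0$, all the actions of this pair lie in $[-\eta,0]$. Make the pair transverse by a much smaller perturbation, the same in $Y$ and $Y_0$. All strips then have area less than $2\eta$, so for small $\eta$ they stay in $U$. Hence
$$CF(L_0,L_1)=CF(L^0_0,L^0_1)$$
as complexes. The signs agree because the brane structures agree on $U$. The same argument gives $CF(L_1,L_2)=CF(L_1^0,L_2^0)$. Let $a$ and $b$ be the classes corresponding to $a^0$ and $b^0$.

*Step 4: their product.* Before perturbation, the three bottoms have actions $-\eta$, $-\eta$ and $-2\eta$. Fix $\eta$, and let the generic perturbations of the triples be sufficiently small and equal near $(x_0,x_0)$.

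By the area formula, a triangle whose output is the bottom of $(L_0,L_2)$ must have both inputs at the bottoms. Its area is then arbitrarily small. On a small sphere about $(x_0,x_0)$ the three Lagrangians are disjoint, and we take $J$ fixed and domain-independent near this sphere. By monotonicity the triangle stays inside it.

These triangles are therefore the same in $Y$ and $Y_0$. Thus $\beta(ba)=\beta(b^0a^0)=\pm1$.

By (3), $ba$ is $\pm1$ plus a nilpotent element of $H^*(X)$, so it is invertible. Replace $b$ by $(ba)^{-1}b$, so that $ba=1$. Then $ab$ is a non-zero idempotent in $\mathrm{End}(\Gamma)\cong H^*(X)$. Since $X$ is connected, $ab=1$. ∎

## 6. Proof of Theorem A

Let $g$ be a Morse function on $X$ equal to $p$ outside a compact set. For small $\kappa>0$, let $K\subset Y$ be the graph of the time-one map of $-\kappa g$. At infinity this map translates $q$ by $-\kappa$, so $(K,\Delta)$ is admissible. Give $K$ the $\pi$-covering from §4.2.

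**Lemma 6.** *$CF(K,\Delta;R)$ is simply acyclic.*

*Proof.* The function $g_0=p-\chi_0$ has type $0$ and agrees with $g$ at infinity. So $K$ is isotopic to $K_0=\Gamma_{-\kappa g_0}$ by a compactly supported exact isotopy.

Choose a compactly supported function $b_1(p)$ that equals $p$ on $[-2,2]$ and satisfies $-\kappa\le b_1'\le1$. Put
$$\chi=(1-\kappa)\psi(r)b_1(p)+\kappa\chi_0.$$
This function is compactly supported and of type $1$. Moreover
$$\partial_p(\chi+\kappa g_0)=(1-\kappa)\psi\, b_1'+\kappa\in[\kappa^2,1].$$
So outside the $W_i$, the map $\varphi_{\chi+\kappa g_0}$ moves $q\in\mathbb R/k\mathbb Z$ by an amount in $(0,1]$. It also sends $W_i$ to $W_{i+1}$. Since $k\ge2$, it has no fixed points.

The functions $\chi$ and $g_0$ Poisson commute, so $K_0\cap\Gamma_\chi=\emptyset$ and $CF(K_0,\Gamma_\chi;R)=0$. The claim follows from Propositions 4 and 5 and Lemma 3(a). ∎

**Lemma 7.** *The direct sum of $k$ copies of the cellular complex $C_*(W,P;R)$ is simply acyclic.*

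*Proof.* We first reduce $CF(K,\Delta;R)$ to a Morse complex.

Choose a compatible almost complex structure $J_X$ on $X$ for which $g$ is Morse–Smale. At infinity, require it to be invariant under the Liouville flow and under $q$-translation, and to satisfy $d\rho\circ J_X=-\lambda$. On $Y$, choose a structure that is of contact type at infinity and equals $(-J_X)\oplus J_X$ near $\Delta$.

Near $\Delta$, make this structure domain-dependent by conjugating $J_X$ with the flow of $\kappa g$. This is the usual choice for which strips near $\Delta$ unfold to Floer cylinders of $(\kappa g,J_X)$ in $X$. The modification has compact support, since the flow preserves $J_X$ at infinity. It tends to zero with $\kappa$.

The maximum principle confines all strips to a compact set independent of $\kappa$. It does the same for the Floer cylinders. The strips have area $O(\kappa)$, so by the mean value inequality they lie near $\Delta$ when $\kappa$ is small.

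For a sufficiently small autonomous Hamiltonian, Floer cylinders of small energy are gradient lines and are regular ([Fl], [HS, §7]). Hence $CF(K,\Delta;R)$ is the Morse complex of $g$ with coefficients in $R$, with differential following $\nabla g$.

For large $\ell$, let $X^c$ be the compact domain bounded by $\{\rho=\ell\}$. At infinity $\nabla\rho$ is the Liouville field, so $d\rho(\nabla g)=p$. Thus $\nabla g$ enters $X^c$ where $p<0$ and exits along
$$\partial_+=\partial X^c\cap\{p\ge0\}.$$
The Morse complex is therefore the complex of a handle decomposition of $X^c$ relative to $\partial_+$. By Lemma 6, $C_*(X^c,\partial_+;R)$ is simply acyclic.

It remains to compute this complex topologically. Before the $W_i$ are inserted, $X^c$ is
$$\{r\le5\ell\}\times(\mathbb R/k\mathbb Z)\times[-\ell,\ell],$$
with corners rounded. The set $\partial_+$ collapses onto the top face $F=\{p=\ell\}$.

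Join the top point of each $D_i$ to $\{p=\ell\}$ by a vertical arc $I_i$. The product collapses onto $F\cup\bigcup_iV\times(I_i\cup D_i)$, and this collapse does not touch the sets $V\times D_i$. So $X^c$ collapses onto
$$F\cup\bigcup_i\big((V\times I_i)\cup W_i\big),$$
where each $W_i$ is attached along a page. The subcomplex $F\cup\bigcup_iV\times I_i$ collapses onto $F$. Excision and Lemma 1(a) now give the claim. ∎

We also use the following standard consequence of the s-cobordism theorem.

**Lemma 8.** *Let $U\subset\operatorname{int}W$ be compact $2n$-manifolds, each having a handle decomposition with handles of index at most $n$. If the inclusion is a simple homotopy equivalence, then $W\setminus\operatorname{int}U$ is a product cobordism.*

*Proof.* By general position, both boundary inclusions of $H=W\setminus\operatorname{int}U$ induce isomorphisms on $\pi_1$, as does $H\to W$. By excision, $C_*(H,\partial U;\mathbb Z\pi_1W)$ is simply acyclic. By duality, $H$ is an h-cobordism. It has dimension at least six and zero torsion, so it is a product. ∎

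*Proof of Theorem A.* By Lemma 7, $C_*(W,P;\mathbb Z\pi)$ is acyclic. Since $P\to W$ is an isomorphism on $\pi_1$, it is a homotopy equivalence. Lemma 7 also gives $k\,\tau(W,P)=0$ for every $k>C$. Taking two consecutive values of $k$ gives
$$\tau(W,P)=0.$$

Identify collars of $M$ in $W$ and $W_0$ symplectically. Push $P$ into this collar and thicken it to a copy $U$ of $V\times D^2$. By Lemma 8, both $W$ and $W_0$ are obtained from $U$ by adding a collar. So there is a diffeomorphism $W_0\to W$ that is the identity on $U$.

The two symplectic forms agree on the deformation retract $U$. They are therefore homotopic as non-degenerate 2-forms.

Finally, two flexible Weinstein structures on a domain of dimension at least six that are homotopic as non-degenerate 2-forms are Weinstein homotopic [CE, Theorem 14.3]. The same holds for Stein structures [CE, Theorem 15.14]. This proves the last assertion. ∎

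## 7. Proof of Theorem B

The map is well defined by Theorem A.

*Injectivity.* Let $W_0,W_1$ be subcritical. Suppose $e\colon W_0\to W_1$ is a simple homotopy equivalence, with a complex isomorphism $TW_0\cong e^*TW_1$.

By the Smale–Hirsch theorem, $e$ is homotopic to an immersion into $\operatorname{int}W_1$ whose differential is homotopic to this isomorphism. The spine of $W_0$ has dimension at most $n-1$. By general position, we may assume that the immersion embeds the spine, and hence a small regular neighbourhood of it. That neighbourhood is a copy of $W_0$.

Lemma 8 now gives a diffeomorphism $W_0\to W_1$ preserving the homotopy class of the almost complex structure. By [CE, Theorem 14.3] and Gray stability, the boundaries are contactomorphic.

*Surjectivity.* Given $(Q,E)$, Wall's classification of stable thickenings [Wa, Proposition 5.1] gives a $2n$-dimensional thickening of $Q$ with handles of index at most $n-1$, whose tangent bundle is stably isomorphic to the real bundle underlying $E$. In this range, stably isomorphic bundles are isomorphic. So $E$ defines an almost complex structure on the thickening. Eliashberg's existence theorem [CE, Theorem 1.5] deforms it to a subcritical Stein structure.

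Complex vector bundles of rank three over a 2-complex are classified by $c_1$. This gives the five-dimensional statement. ∎

## 8. Proof of Theorem C

We use Bass's Nil groups. These were used to produce infinitely many simple homotopy types of manifolds in [NNP].

Let $\pi=C_4\times\mathbb Z$, and let $Q$ be the 2-complex of the presentation
$$\langle u,t\mid u^4,\ utu^{-1}t^{-1}\rangle.$$
Put $\Lambda=\mathbb Z[C_4]$, so that $\mathbb Z\pi=\Lambda[t^{\pm1}]$. The fundamental theorem of K-theory [We2, III.3] gives
$$K_1(\mathbb Z\pi)=K_1(\Lambda)\oplus K_0(\Lambda)\oplus NK_1(\Lambda)\oplus NK_1(\Lambda).$$
The last two summands come from $\Lambda[t]$ and $\Lambda[t^{-1}]$. The standard involution $x\mapsto\bar x$ exchanges them.

The group $NK_1(\Lambda)$ is infinite [We1]. Hence
$$\mathcal N=\{x-\bar x: x\in NK_1(\Lambda)\subset K_1(\Lambda[t])\}$$
is an infinite subgroup of $K_1(\mathbb Z\pi)$, and it injects into $\mathrm{Wh}(\pi)$.

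**Lemma 9.** *If a self-homotopy equivalence of $Q$ induces the identity on $\pi$ and has torsion $y\in\mathcal N$, then $y=0$.*

*Proof.* Put $s=1-t$ and $A=\mathbb Z\pi[s^{-1}]$. We first show that $\mathcal N$ injects into $K_1(A)/A^\times$.

For each of the rings $\Omega=\Lambda[t]$ and $\Omega=\mathbb Z\pi$, there is an exact localization sequence
$$K_1\mathbf H_s(\Omega)\to K_1(\Omega)\to K_1(\Omega[s^{-1}]).$$
Here $\mathbf H_s(\Omega)$ is the category of $s$-power torsion modules with a finite resolution by finitely generated projectives. The two rings agree modulo every power of $s$, so their categories $\mathbf H_s$ are equivalent [We2, V.7].

For $\Omega=\Lambda[t]=\Lambda[s]$, the second arrow is injective by the fundamental theorem, so the first arrow is zero. By naturality, the first arrow is also zero for $\Omega=\mathbb Z\pi$. Thus $K_1(\mathbb Z\pi)\to K_1(A)$ is injective.

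Since $\Lambda$ is reduced, $\Lambda[t]^\times=\Lambda^\times$. So every element of $\mathcal N$ has determinant $1$. The determinant splits $A^\times\to K_1(A)$, and the injectivity claim follows.

The differentials in $C_*(Q;A)$ are
$$\partial e_u=u-1,\qquad \partial e_t=t-1,$$
$$\partial e_1=(1+u+u^2+u^3)e_u,\qquad \partial e_2=(1-t)e_u+(u-1)e_t.$$
Since $1-t$ is a unit, this complex is chain homotopy equivalent to the free module $A$ placed in degree two. The torsion of any $A$-linear self-equivalence of it is therefore represented by a unit of $A$. Hence $y$ vanishes in $K_1(A)/A^\times$, and so $y=0$. ∎

*The contact structures.* Let $W_0$ be a subcritical domain of dimension $2n$ with spine $Q$, and let $(M,\xi)$ be its boundary.

Given $y=x-\bar x\in\mathcal N$, take an h-cobordism $H$ on $M$ with torsion $x$. Let $H_y$ be its double along the other end. This is an h-cobordism from $M$ to $M$. Since $\dim M$ is odd, Milnor's duality formula [Mi, §10] shows that its torsion is $x-\bar x=y$.

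Because $\chi(H,M)=0$, there is a nowhere vanishing vector field on $H$ pointing inward at one end and outward at the other. It gives a splitting $TH=F\oplus\mathbb R$, where $F$ restricts to the tangent bundles of the ends. Reversing the vector field on the second half of the double identifies $TH_y$ with the pullback of $F\oplus\mathbb R$ under the fold map.

Extend the complex structure on $TM\oplus\mathbb R$ defined by $\xi$ over $H$, and pull it back to $H_y$. The result induces the same almost contact structure on both ends of $H_y$.

The cobordism $H_y$ has a handle decomposition with handles of index $2$ and $3$. By [CE, Theorem 13.1], it carries a flexible Weinstein structure in this formal class, with negative end $(M,\xi)$. Let $(M,\xi_y)$ be its positive end. Then:

- $\xi_y$ is homotopic to $\xi$ as an almost contact structure;
- $\xi_y$ is Stein fillable, by $W_y=W_0\cup H_y$;
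- the symplectizations of $\xi_y$ and $\xi$ are exact symplectomorphic, by Courte's theorem [Co1].

*A contactomorphism $f\colon(M,\xi_y)\to(M,\xi_z)$ forces $W_y$ and $W_z$ to be simple homotopy equivalent.* Attach to $\partial W_y$ a flexible Weinstein h-cobordism $H'$ of torsion $-y$. Then $W_y\cup H'$ is flexible, and smoothly it is $W_0$ with a collar attached. By [CE, Theorem 14.3], its boundary is contactomorphic to $(M,\xi)$. Let $P$ be a page in this boundary.

Both $W_y\cup H'$ and $W_z\cup_fH'$ are Weinstein fillings of it. By Theorem A, $P$ includes into each by a simple homotopy equivalence.

Homotope $P\to H'$ to a map $j\colon P\to\partial W_y$, and identify all fundamental groups with $\pi_1H'$. The inclusions $W_y\to W_y\cup H'$ and $W_z\to W_z\cup_fH'$ have the same torsion, namely that of $H'$. So $j\colon P\to W_y$ and $f\circ j\colon P\to W_z$ are homotopy equivalences with the same torsion. Composing the second with a homotopy inverse of the first gives a simple homotopy equivalence $W_y\to W_z$.

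*Counting.* The inclusion $Q\to W_y$ has torsion $y$ and identifies $\pi_1W_y$ with $\pi$. A simple homotopy equivalence $W_z\to W_{z'}$ inducing the identity on $\pi$ gives a self-equivalence of $Q$ with torsion $z-z'$. By Lemma 9, $z=z'$.

So for fixed $y$ and a fixed automorphism of $\pi$, at most one $z$ admits a simple homotopy equivalence $W_y\to W_z$ inducing that automorphism. The group $\mathrm{Aut}(C_4\times\mathbb Z)$ is finite. Hence each contactomorphism class contains $\xi_z$ for only finitely many $z\in\mathcal N$. Since $\mathcal N$ is infinite, there are infinitely many classes. ∎
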